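# No smooth Lorentzian metric is scattering rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth Lorentzian metric in dimension at least three can be perturbed, in an arbitrarily small open set and by an arbitrarily small amount in $C^\infty$, so that its conformal geometry changes while every light ray leaves the perturbed region exactly as before. For Minkowski space it is enough to perturb the speed of light $c(t,x)$. We also show that the light ray transform has an infinite-dimensional kernel for a dense set of smooth metrics, both on functions and on tensors of every order modulo gauge.

## 1. Introduction

### 1.1. The problems and previous results

Let $(M,g)$ be a smooth Lorentzian manifold of dimension $1+n$, $n\ge2$. Its *scattering relation* sends the point and covector with which a null geodesic enters $M$ to those with which it leaves. The *light ray transform* of a symmetric $q$-tensor $F$ is
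$$L_gF(\gamma)=\int F(\dot\gamma,\dots,\dot\gamma)\,ds ,$$
where $\gamma$ is an affinely parametrized null geodesic. A *gauge field* is a tensor $d^sv+g\cdot w$, where $d^s$ is the symmetrized covariant derivative and the dot is the symmetric product. For $q=0$ the only gauge field is zero.

Stefanov [S1] showed that the scattering data linearize to $L_g$ on 2-tensors. In [S1, §3.3] he posed two problems, to be solved under suitable geometric assumptions.

1. Does the scattering relation determine $g$ up to a conformal factor and a diffeomorphism fixing the boundary?
2. Does $L_gF=0$ imply that $F$ is a gauge field?

The positive results on the first problem require extra structure. Stefanov proved rigidity theorems for stationary metrics [S1] and local rigidity for analytic metrics [S2]. Yi and Zhang [YZ] proved global analytic results from scattering data near the light cone. Paternain and Woolgar [PW, Question 1.2] asked whether an asymptotically anti-de Sitter spacetime must be conformal to anti-de Sitter space if all light rays from each point at infinity refocus at its antipode. They proved this for stationary spacetimes, and in dimensions 3 and 4 under the null energy condition.

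The light ray transform is injective on compactly supported functions in Minkowski space [S3]. Under geometric hypotheses it is injective in analytic [S4] and stationary [FIO, OPS] spacetimes, and [FIO] also treats tensors in the static case. It does not detect timelike singularities [LOSU] and is unstable [BMO]. Injectivity has been open even for functions and small perturbations of Minkowski space; see [VW, §9] and [ORS, §1.2].

For the richer data given by the wave equation, Oksanen, Rakesh and Salo [ORS] proved uniqueness near Minkowski space. That problem has counterexamples on certain non-compact domains [OS].

### 1.2. New results

We answer both problems negatively. Let $U$ be a nonempty open subset of the interior of $M$.

**Definition.** A metric $\tilde g$ is an *invisible perturbation of $g$ in $U$* if there is a coordinate cylinder $\mathcal B\Subset U$ such that:

- $\tilde g-g$ has compact support in $\mathcal B$;
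- no null geodesic of either metric is trapped in $\mathcal B$;
- null geodesics of $g$ and $\tilde g$ that enter $\mathcal B$ with the same position and velocity leave it with the same position and velocity.

It is *strongly invisible* if they also leave at the same value of the affine parameter.

An invisible perturbation changes no scattering relation measured outside $U$.

**Theorem A.** *Every $C^\infty$ neighbourhood $\mathcal N$ of $g$ contains uncountably many strongly invisible perturbations of $g$ in $U$, no two of which are conformally diffeomorphic.*

*More precisely, there is a nonempty open set $W\subset U$ such that, for each $\mathcal N$, every metric sufficiently $C^\infty$-close to $g$ agrees on $W$ with a strongly invisible perturbation in $\mathcal N$.*

**Theorem B.** *Every $C^\infty$ neighbourhood of $g$ contains a metric $\tilde g$, equal to $g$ outside a compact subset of $U$, with the following property. For every $q\ge0$ there is an infinite-dimensional space of smooth symmetric $q$-tensors, compactly supported in $U$, which integrate to zero over every null $\tilde g$-geodesic segment with endpoints outside $U$. No nonzero element of this space is a gauge field for $\tilde g$.*

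In Minkowski space we need only the metrics $-c(t,x)^2dt^2+dx^2$ with $c-1\in C_c^\infty$. Label straight light rays by their data $(x,\xi)\in T^*\mathbb R^n\setminus0$ at $t=0$. The *scattering map* of such a metric sends the incoming straight ray to the outgoing one. It commutes with dilations in $\xi$ and preserves $\xi\cdot dx$.

**Theorem C.** *Let $g$ be the Minkowski metric on $\mathbb R^{1+n}$, $n\ge2$.*

*(a) There are functions $c$, arbitrarily $C^\infty$-close to $1$, for which $-c^2dt^2+dx^2$ is an invisible perturbation of $g$ in $U$ and is not conformally flat.*

*(b) The metric in Theorem B can be taken of the form $-c^2dt^2+dx^2$.*

*(c) Fix $R,\delta>0$ and $k\in\mathbb N$. Let $S$ be a diffeomorphism of $T^*\mathbb R^n\setminus0$ that commutes with dilations, preserves $\xi\cdot dx$, is the identity for $|x|\ge R$, and is sufficiently $C^\infty$-close to the identity. Then $S$ is the scattering map of some $-c^2dt^2+dx^2$ with $\operatorname{supp}(c-1)\subset[-\delta,0]\times\overline B_{R+\delta}$ and $\|c-1\|_{C^k}\le\delta$.*

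Thus no open condition on the metric, such as absence of conjugate points or a convex foliation, gives scattering rigidity. Minkowski space is not rigid even though its linearized problem is injective. By [ORS], the metrics in (a) are distinguished from Minkowski space by waves, although not by rays. Theorem A applied to anti-de Sitter space answers the question of Paternain and Woolgar negatively in every dimension. Our perturbations are not required to satisfy field equations or energy conditions.

### 1.3. The method

A rapid oscillation of the metric with a timelike phase has a negligible linear effect on light rays. Its quadratic effect is an explicit function of the direction of the ray. As the phase approaches the light cone, this function concentrates near one direction. We can therefore produce any spherical polynomial of degree $\mu$ at a cost polynomial in $\mu$ (§4).

Once the oscillation is switched off, the scattering map varies only at frequency $\mu$, and not at the much higher frequency of the oscillation (§5). The remaining error can then be corrected in a later time interval (§6). Infinitely many corrections, accumulating at one instant, remove the error exactly and converge in $C^\infty$ (§7).

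The use of the quadratic effect of oscillations goes back to Nash [N]. The iteration is in the spirit of Moser [M], and §5 is a quantitative form of classical averaging. Burago and Ivanov [BI] proved an analogue of Theorem C(c) for Finsler metrics, and Boman [B] constructed non-injective weighted Radon transforms. In those settings one may choose an arbitrary function of position and direction. Here we choose only functions on spacetime.

## 2. The correction theorem

Let $h=h(t,x)$ be a smooth family of Riemannian metrics on $\mathbb R^n$, Euclidean outside a compact subset of $\mathbb R^{1+n}$. Put
$$H(t,x,\xi)=(h^{ij}\xi_i\xi_j)^{1/2},\qquad H_0=H|_{t=0},\qquad g_b=-(1+b(t,x))^2dt^2+h .$$

Let $Z=\mathbb R^n\times(\mathbb R^n\setminus0)$, with points $z=(x,\xi)$. All functions on $Z$ are smooth and positively homogeneous in $\xi$. All maps of $Z$ are smooth and commute with dilations. Write
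$$\|v\|_i=\max_{|\gamma|\le i}\ \sup_{|\xi|=1}|\partial_z^\gamma v|,\qquad \mathsf X_G=\partial_\xi G\cdot\partial_x-\partial_xG\cdot\partial_\xi .$$

Future null geodesics of $g_b$, lifted to the cotangent bundle and parametrized by $t$, are the trajectories of the Hamiltonian $(1+b)H$. Indeed, where $\xi_0=-(1+b)H$, the Hamilton field of $\frac12(H^2-(1+b)^{-2}\xi_0^2)$ is $H/(1+b)$ times that of $\xi_0+(1+b)H$. A conformal metric $\Omega g_b$ has the same trajectories, with affine parameter
$$ds=\Omega\,(1+b)\,H^{-1}\,dt. \tag{2.1}$$

Let $b$ have compact support in $(-1,0]\times\mathbb R^n$. Let $\Phi^b_{t,t'}$ be the flow of $(1+b)H$ from time $t'$ to time $t$, and write $\Phi=\Phi^0$. Define
$$S_b=\Phi^b_{0,-1}\circ\Phi_{-1,0},\qquad I_bF(z)=\int_{-1}^0F(t,\Phi^b_{t,0}z)\,dt .$$
The flows, and hence $S_b$, preserve $\xi\cdot dx$.

Fix an integer $q\ge0$ and a smooth function $\sigma(t,z)$ of degree $q-1$. The function $\sigma$ is needed only to match affine parameters.

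A *state of radius $R$* is a pair $\Sigma=(E,u)$. Here $E$ is a diffeomorphism of $Z$ preserving $\xi\cdot dx$, $u$ is a real function of degree $q-1$, and $E=\mathrm{Id}$, $u=0$ for $|x|\ge R$. A *control* is a pair $(b,f)$ of real smooth functions on $\mathbb R^{1+n}$ with compact support in $(-1,0]\times\mathbb R^n$. Controls act on states by
$$(b,f)\cdot(E,u)=\Big(S_b\circ E,\ \ u\circ S_b^{-1}+I_b\big(fH^{q-1}+\mathsf X_{bH}\sigma\big)\Big).$$

Suppose $(b_1,f_1)$ vanishes for $t\ge t_*$ and $(b_2,f_2)$ vanishes for $t\le t_*$. Then $S_{b_1+b_2}=S_{b_2}S_{b_1}$, and $\Phi^{b_1+b_2}_{t,0}=\Phi^{b_1}_{t,0}S_{b_2}^{-1}$ for $t\le t_*$. Hence
$$(b_1+b_2,f_1+f_2)\cdot\Sigma=(b_2,f_2)\cdot\big((b_1,f_1)\cdot\Sigma\big). \tag{2.2}$$

**Theorem 2.1.** *Fix $R>0$, $0<\delta<1$ and $k\in\mathbb N$. There are $m\in\mathbb N$ and $\epsilon_0>0$ with the following property. For every state of radius $R$ with $\|E-\mathrm{Id}\|_m+\|u\|_m\le\epsilon_0$, there is a control supported in $[-\delta,0]\times\overline B_{R+\delta}$ such that*
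$$\|b\|_{C^k}+\|f\|_{C^k}\le\delta,\qquad (b,f)\cdot(E,u)=(\mathrm{Id},0).$$

The proof occupies §§3–7. It uses a large parameter $\mu$ and two exponents $D,m$. Constants may depend on $n,h,q,\sigma,R,D,m$ and on the number of derivatives taken. They never depend on $\mu$ or on the state. The notation $O(\cdot)$ refers to $\|\cdot\|_0$.

## 3. Preliminaries

We use the standard interpolation and composition inequalities [H, Appendix A]. First,
$$\|v\|_1\le C\|v\|_0^{1-1/m}\|v\|_m^{1/m}. \tag{3.1}$$
If $\|E-\mathrm{Id}\|_1\le c_0$, a small dimensional constant, then for $i\ge1$
$$\|v\circ E-v\|_0\le C\|v\|_1\|E-\mathrm{Id}\|_0,\qquad \|v\circ E\|_i\le C_i\big(\|v\|_i+\|v\|_1\|E-\mathrm{Id}\|_i\big). \tag{3.2}$$

Let $Y_t$ be a dilation-invariant vector field, let $\Theta$ be its flow over a time interval of length at most one, and let $0<\beta\le1\le\mu$. Then
$$\|Y_t\|_i\le C_i\beta\mu^{i-1}\ \ (i\ge1)\quad\Longrightarrow\quad\|\Theta^{\pm1}-\mathrm{Id}\|_i\le C_i'\beta\mu^{i-1}\ \ (i\ge1). \tag{3.3}$$
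Indeed, $|\xi|$ changes by a bounded factor along the flow. By induction, each derivative of $\Theta-\mathrm{Id}$ of order $i\ge 1$ solves a linear equation with bounded coefficients and a source of size $C_i\beta\mu^{i-1}$. Gronwall's inequality gives (3.3).

A homogeneous canonical map near the identity is controlled by one scalar function. For $E=(X,\Xi)$ put
$$\mathcal A(E)=\Xi\cdot(X-x),$$
which has degree one.

**Lemma 3.1.** *If $E$ preserves $\xi\cdot dx$ and $\|E-\mathrm{Id}\|_1\le c_0$, then*
$$\|E-\mathrm{Id}\|_0\le C\|\mathcal A(E)\|_1,\qquad\|\mathcal A(E)\|_i\le C_i\|E-\mathrm{Id}\|_i .$$

*Proof.* Since $\Xi\cdot dX=\xi\cdot dx$, we have
$$d\mathcal A(E)=(X-x)\cdot d\Xi+(\xi-\Xi)\cdot dx .$$
The $d\xi$ components control $X-x$, because $\partial_\xi\Xi$ is close to the identity matrix. The $dx$ components then control $\Xi-\xi$. The second inequality is the usual product estimate. ∎

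**Lemma 3.2.** *We have $\partial_\tau S_{\tau b}=\mathsf X_{G_\tau}\circ S_{\tau b}$, where $G_\tau=I_{\tau b}(bH)$.*

*Proof.* By variation of constants,
$$\partial_\tau S_{\tau b}=\Big(\int_{-1}^0(\Phi^{\tau b}_{0,t})_*\mathsf X_{(bH)(t)}\,dt\Big)\circ S_{\tau b}.$$
A symplectic map $\Theta$ pushes $\mathsf X_G$ forward to $\mathsf X_{G\circ\Theta^{-1}}$. ∎

## 4. Decomposing functions of direction

In §§4–5, $q$ is any fixed nonnegative integer. We will use the results both for the given $q$ and for $q=2$. Set
$$\kappa=\cosh\frac1{4\mu},\qquad T=\mu^{-2n-9},\qquad\rho=T^{-n}=\mu^A,\qquad\lambda=\rho^3,$$
where $A=n(2n+9)$. The quadratic effect of an oscillation will be described by
$$K_q(s)=\frac{qs}{\kappa-s}+\frac{1-s^2}{(\kappa-s)^2}=-(q+1)+\frac{(q+2)\kappa}{\kappa-s}-\frac{\kappa^2-1}{(\kappa-s)^2}. \tag{4.1}$$
On $[-1,1]$ we have $|K_q|\le C\mu^2$ and $|K_q'|\le C\mu^4$. Define
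$$\mathcal K_qv(\omega)=\int_{S^{n-1}}K_q(\omega\cdot\theta)v(\theta)\,d\theta .$$
The function $\overline K_q=\mathcal K_q1$ is a constant, and $|\overline K_q|\le C\mu^2$.

**Lemma 4.1.** *For large $\mu$ and $1\le\ell\le\mu$, the operator $\mathcal K_q$ acts on spherical harmonics of degree $\ell$ by a scalar that is at least $c\mu^{3-n}$, with $c>0$.*

*Proof.* Put $\zeta=1/(4\mu)$, $n'=n/2-1\ge0$ and $p=\ell+n'$. Let $\mathbf I_p$ be the modified Bessel function, which is positive on $(0,\infty)$. For a harmonic $Y$ of degree $\ell$ we have the classical formulas
$$\int_{S^{n-1}}e^{y\omega\cdot\theta}Y(\theta)\,d\theta=(2\pi)^{n/2}y^{-n'}\mathbf I_p(y)Y(\omega),\qquad \mathcal L:=\int_0^\infty e^{-y\cosh\zeta}\,\mathbf I_p(y)\,dy=\frac{e^{-p\zeta}}{\sinh\zeta}.$$
Let $\mathbb E$ denote the mean for the probability measure $\mathcal L^{-1}e^{-\kappa y}\mathbf I_p(y)\,dy$. Differentiating the second formula in $\zeta$ gives
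$$\mathbb Ey=\frac{\kappa+p\sinh\zeta}{\sinh^2\zeta}.$$

Insert $(\kappa-s)^{-1}=\int_0^\infty e^{-(\kappa-s)y}dy$ and $(\kappa-s)^{-2}=\int_0^\infty ye^{-(\kappa-s)y}dy$ in (4.1). The constant term does not contribute, since $\ell\ge1$. The eigenvalue is therefore
$$(2\pi)^{n/2}\,\mathcal L\ \mathbb E\Big[y^{-n'}\big((q+2)\kappa-y\sinh^2\zeta\big)\Big].$$
Both factors in the bracket are nonincreasing in $y$. By Chebyshev's integral inequality, the mean is at least
$$\mathbb E[y^{-n'}]\,\big((q+1)\kappa-p\sinh\zeta\big).$$
For large $\mu$ we have $p\sinh\zeta\le\frac12$, $\mathcal L\ge c\mu$ and $\mathbb Ey\le C\mu^2$. Jensen's inequality gives $\mathbb E[y^{-n'}]\ge(\mathbb Ey)^{-n'}\ge c\mu^{2-n}$. ∎

We now discretize. Let $\mathsf B(x)$ be the positive square root of $(h^{ij}(0,x))$, and put $\omega(x,\xi)=\mathsf B(x)\xi/|\mathsf B(x)\xi|$. Partition $S^{n-1}$ into $J\le CT^{1-n}$ cells of positive measure and diameter at most $T$. Choose a point $\nu_j$ in each cell, and put
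$$s_j(x,\xi)=\omega(x,\xi)\cdot\omega(x,\nu_j).$$
This is the cosine of the $h(0,x)$-angle between the covectors $\xi$ and $\nu_j$.

Let $r_j(x)>0$ be the measure of the $j$th cell times the Jacobian at $\nu_j$ of the diffeomorphism $\omega(x,\cdot)$ of $S^{n-1}$. With $\bar r_j=\sup r_j$, we have $|\partial^\gamma r_j|\le C_\gamma r_j$ and $\sum\bar r_j\le C$. Comparing an integral with its Riemann sum gives
$$\sum_{j=1}^Jr_j(x)K_q(s_j)\,v(\omega(x,\nu_j))=(\mathcal K_qv)(\omega(x,\xi))+O\big(T\mu^4\|v\|_{C^1(S^{n-1})}\big). \tag{4.2}$$

**Lemma 4.2.** *Let $e$ be real, of degree $q-1$, and zero for $|x|\ge R'$. There are real smooth functions $v_0(x),\dots,v_J(x)$, zero for $|x|\ge R'+1/\mu$, such that $\|v_j\|_i\le C_i\mu^{2n-2+i}\|e\|_0$ for all $i$, and*
$$e=H_0^{q-1}\Big(v_0+\sum_{j=1}^Jr_jv_jK_q(s_j)\Big)+O\big(\mu^{n-m}\|e\|_m+\mu^{-3}\|e\|_0\big).$$

*Proof.* We use three standard facts [DX]. Spherical polynomials of degree at most $\mu$ satisfy $\|Y\|_\infty\le C\mu^{(n-1)/2}\|Y\|_{L^2}$. They also satisfy $\|Y\|_{C^i}\le C_i\mu^i\|Y\|_\infty$. A $C^m$ function can be uniformly approximated by such polynomials to within $C\mu^{-m}$ times its $C^m$ norm.

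Write $e=H_0^{q-1}\hat e(x,\omega(x,\xi))$. Choose $\varrho\in C_c^\infty(B_1)$ with integral one and vanishing moments of orders $1,\dots,m$. Convolve $\hat e$ in $x$ with $\mu^n\varrho(\mu x)$, and project orthogonally in $\omega$ onto harmonics of degree at most $\mu$. Call the result $e_\mu$. The projection has norm at most $C\mu^{(n-1)/2}$ on $L^\infty$, so
$$|\hat e-e_\mu|\le C\mu^{n-m}\|e\|_m.$$

Let $v_0(x)$ be the spherical mean of $e_\mu$. By Lemma 4.1, $e_\mu-v_0=\mathcal K_qv$ for a function $v(x,\theta)$ that is a spherical polynomial of degree at most $\mu$ in $\theta$ and satisfies
$$\|\partial_x^\gamma v(x,\cdot)\|_{L^2}\le C_\gamma\mu^{n-3+|\gamma|}\|e\|_0.$$
Hence $\|v\|_{C^i}\le C_i\mu^{2n-2+i}\|e\|_0$. Put $v_j(x)=v(x,\omega(x,\nu_j))$ and apply (4.2). ∎

## 5. Averaging

### 5.1. Phases

Divide $(-T,-T/2)$ into $J$ equal open intervals $\Delta_j$. Their length is at least $c/\rho$. Choose real $\psi_j\in C_c^\infty(\Delta_j)$ with
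$$\int\psi_j^2\,dt=1,\qquad|\psi_j^{(i)}|\le C_i\rho^{i+1/2}.$$
For $-T\le t\le0$ put
$$\phi_j(t,x)=\kappa\,t\,H_0(x,\nu_j)-\nu_j\cdot x,\qquad P_0=\partial_t+\mathsf X_H,\qquad w_j=P_0\phi_j .$$
At $t=0$,
$$w_j=H_0(x,\nu_j)(\kappa-s_j). \tag{5.1}$$
All derivatives of $w_j$ are uniformly bounded for $\frac12\le|\xi|\le2$. Since $T\ll\mu^{-2}$, we have $w_j\ge c\mu^{-2}$ on $[-T,0]\times Z$.

Write $F\in\mathcal S(\beta)$ if $F$ is a function on $[-T,0]\times Z$ such that
$$\|\partial_t^lF(t,\cdot)\|_i\le C_{l,i}\,\beta\,\rho^l\mu^i\qquad\text{for all }l,i .$$
It is important that a $z$-derivative costs only $\mu$. We claim that
$$1/w_j\in\mathcal S(\mu^2). \tag{5.2}$$
Taylor's formula in the direction $-\partial_zw_j$, together with $w_j\ge0$ and the uniform $C^2$ bound, gives $|\partial_zw_j|\le C\sqrt{w_j}\le C\mu w_j$ at $|\xi|=1$. Every other derivative is bounded by $C\le C'\mu^2w_j$. Thus $|\partial_t^l\partial_z^\gamma w_j|\le C\rho^l\mu^{|\gamma|}w_j$, and (5.2) follows from the chain rule.

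Write $\phi=\phi_j$ and $w=w_j$ for $t\in\Delta_j$. Let $\mathcal O(\beta)$ be the class of expressions
$$F=\sum_{|p|\le C}F_p\,e^{\mathrm ip\lambda\phi},\qquad F_p\in\mathcal S(\beta),$$
in which $F_p$, for $p\ne0$, has $t$-support in a compact subset of $\bigcup\Delta_j$. We regard the coefficients as part of the data and call $\langle F\rangle=F_0$ the *mean*. Integrals $I_bF$ of such expressions are taken over $[-T,0]$.

### 5.2. The fast frequency disappears from the integrals

Define $Q$ and $\mathcal R_0$ by
$$QF=\int_{-T}^tF_0(t',\Phi_{t',t}z)\,dt'+\sum_{p\ne0}\frac{F_p}{\mathrm ip\lambda w}e^{\mathrm ip\lambda\phi},\qquad \mathcal R_0F=-\sum_{p\ne0}P_0\Big(\frac{F_p}{\mathrm ip\lambda w}\Big)e^{\mathrm ip\lambda\phi}.$$
Then $P_0QF=F-\mathcal R_0F$. Put $\eta=\rho\mu^2/\lambda=\mu^2\rho^{-2}$.

**Lemma 5.1.** *Let $\alpha\le\lambda^{-2}$ be a fixed power of $\mu$. Let $b\in\mathcal O(\alpha)$ be real, independent of $\xi$, and compactly supported in $\bigcup\Delta_j\times\mathbb R^n$. Put $V=\mathsf X_{bH}$. For $F\in\mathcal O(\beta)$,*
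$$\|I_bF\|_i\le C_i\beta\mu^i,\qquad I_bF=I_0\langle F\rangle+O(\beta\eta). \tag{5.3}$$
*If $\langle F\rangle=0$, then*
$$\|I_bF\|_i\le C_i\alpha\beta\mu^{3+i},\qquad I_bF=-I_0\langle VQF\rangle+O(\alpha\beta\mu^3\eta). \tag{5.4}$$
*The constants may depend on the exponent of $\alpha$.*

*Proof.* By (5.2), $Q$ maps $\mathcal O(\beta)$ to itself, and it maps elements with zero mean into $\mathcal O(\beta\mu^2/\lambda)$. Also $\mathcal R_0F\in\mathcal O(\eta\beta)$, and $\langle\mathcal R_0F\rangle=0$.

We have $V=b\,\mathsf X_H-H\,\partial_xb\cdot\partial_\xi$, and $\phi$ does not depend on $\xi$. So $V$ maps $\mathcal O(\beta)$ into $\mathcal O(\alpha\lambda\mu\beta)$. Since $\alpha\lambda\mu\le\eta$, we obtain:

- $\mathcal R:=\mathcal R_0-VQ$ maps $\mathcal O(\beta)$ into $\mathcal O(\eta\beta)$;
- $VQ$ maps elements of $\mathcal O(\beta)$ with zero mean into $\mathcal O(\alpha\beta\mu^3)$.

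Now $(P_0+V)QF=F-\mathcal RF$, and $P_0+V$ is differentiation along the perturbed flow. The function $QF$ vanishes at $t=-T$ and equals $I_0\langle F\rangle$ at $t=0$. Integration gives $I_bF=I_0\langle F\rangle+I_b\mathcal RF$. Iterating,
$$I_bF=\sum_{j<N}I_0\langle\mathcal R^jF\rangle+I_b\mathcal R^NF. \tag{5.5}$$

For $i\ge1$ we have $\|\mathsf X_{(1+b)H}\|_i\le C_i(1+\alpha\lambda^{i+1})\le C_i'\lambda^{i-1}$. Apply (3.3) with $\lambda$ in place of $\mu$. The chain rule then gives
$$\|I_b\mathcal R^NF\|_i\le C_{i,N}\,\beta\,\eta^N\lambda^i .$$
For each $i$ choose $N\ge2$, independent of $\mu$, with $\eta^N\lambda^i\le\alpha\eta$. The remainder in (5.5) then satisfies all the required bounds.

The other terms involve only the unperturbed flow, so $\|I_0\langle\mathcal R^jF\rangle\|_i\le C\beta\eta^j\mu^i$. This proves (5.3).

If $\langle F\rangle=0$, use the identity
$$\mathcal R^j=\mathcal R_0^j-\sum_{l=0}^{j-1}\mathcal R^{j-1-l}\,VQ\,\mathcal R_0^l .$$
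It gives $\langle\mathcal R^jF\rangle\in\mathcal S(\alpha\beta\mu^3\eta^{j-1})$ for $j\ge1$. Since $\langle\mathcal RF\rangle=-\langle VQF\rangle$, (5.4) follows. ∎

### 5.3. The quadratic effect

Fix $D\ge14A$, and put
$$\epsilon=\mu^{-D}\le\rho^{-14},\qquad\Lambda=\epsilon\mu^{2n}.$$
Consider
$$b=\psi_1^2a_0+\sum_{j=1}^J\psi_ja_j\cos\lambda\phi_j,\qquad\tilde f=\psi_1^2\tilde a_0+\sum_{j=1}^J\psi_j\tilde a_j\cos\lambda\phi_j . \tag{5.6}$$
The coefficients are real functions of $x$, supported in $B_{R+2}$, and we assume that for all $i$
$$\|a_0\|_i+\|\tilde a_0\|_i\le C_i\Lambda\mu^{2+i},\qquad\|a_j\|_i+\|\tilde a_j\|_i\le C_i(\Lambda\bar r_j)^{1/2}\mu^i\quad(j\ge1). \tag{5.7}$$

**Lemma 5.2.** *Under these assumptions,*
$$I_b(\tilde fH^{q-1})=H_0^{q-1}\Big(\tilde a_0+\frac12\sum_{j=1}^Ja_j\tilde a_jK_q(s_j)\Big)+O(\epsilon\mu^{-3}), \tag{5.8}$$
$$\|I_b(\tilde fH^{q-1})\|_i\le C_i\epsilon\rho^2\mu^{i-2},\qquad\|I_b(\mathsf X_{bH}\sigma)\|_i\le C_i\epsilon\rho^5\mu^{i-2}. \tag{5.9}$$

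*Proof.* Put $\alpha=\mu(\rho\Lambda)^{1/2}$. Our choice of parameters gives
$$\alpha\le\epsilon^{1/2}\rho\le\lambda^{-2},\qquad\alpha^2\mu^3\le\epsilon\rho^2\mu^{-2},\qquad\alpha^2\mu^3\eta\le\epsilon\mu^{-3}.$$
The oscillating parts of $b$ and $\tilde f$ lie in $\mathcal O(\alpha)$, and their means lie in $\mathcal S(\alpha^2)$. The oscillating part of $\mathsf X_{bH}\sigma$ lies in $\mathcal O(\alpha\lambda)$, and its mean lies in $\mathcal S(\alpha^2\mu)$. Applying (5.4) to the oscillating parts and (5.3) to the means proves (5.9).

Let $F$ be the oscillating part of $\tilde fH^{q-1}$. The same estimates give
$$I_b(\tilde fH^{q-1})=I_0\big(\psi_1^2\tilde a_0H^{q-1}-\langle VQF\rangle\big)+O(\epsilon\mu^{-3}). \tag{5.10}$$
On $\Delta_j$ we have $QF=\psi_j\tilde a_jH^{q-1}(\lambda w_j)^{-1}\sin\lambda\phi_j$. Therefore
$$\langle b\,\mathsf X_HQF\rangle=\tfrac12\psi_j^2a_j\tilde a_j\,\frac{H^{q-1}}{w_j}\,\partial_x\phi_j\cdot\partial_\xi H,$$
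$$\langle-H\,\partial_xb\cdot\partial_\xi QF\rangle=\tfrac12\psi_j^2a_j\tilde a_j\,H\,\partial_x\phi_j\cdot\partial_\xi\frac{H^{q-1}}{w_j}.$$
Adding these,
$$-\langle VQF\rangle=\frac12\sum_j\psi_j^2a_j\tilde a_j\Gamma_j,\qquad\Gamma_j=-\partial_x\phi_j\cdot\partial_\xi\frac{H^q}{w_j}.$$

At $t=0$ we have $-\partial_x\phi_j=\nu_j$. For $\hat\nu=\nu_j/H_0(x,\nu_j)$ we have $\hat\nu\cdot\partial_\xi H_0=s_j$ and $\hat\nu\cdot\partial_\xi s_j=(1-s_j^2)/H_0$. So (5.1) gives
$$\Gamma_j|_{t=0}=H_0^{q-1}K_q(s_j).$$

Finally, in (5.10) replace the argument $(t,\Phi_{t,0}z)$ by $(0,z)$ in every factor except the $\psi_j$. These points are $O(T)$ apart. We have $|\Gamma_j|\le C\mu^4$, the first derivatives of $\Gamma_j$ in $(t,z)$ are $O(\mu^6)$, and $\sum\bar r_j\le C$. The total error is thus $O(T\Lambda\mu^6)=O(\epsilon\mu^{-3})$. Since $\int\psi_j^2=1$, (5.8) follows. ∎

## 6. One correction step

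For a state $\Sigma=(E,u)$ put
$$N_i^\mu(\Sigma)=\|E-\mathrm{Id}\|_i+\rho^{-6}\|u\|_i .$$
This quantity is nonincreasing in $\mu$.

**Proposition 6.1.** *Let $D\ge14A$ and $m\ge2A+2$. Let $\mu$ be sufficiently large, and put $\epsilon=\mu^{-D}$. Suppose that $\Sigma$ has radius $R'\in[R,R+1]$ and that*
$$N_0^\mu(\Sigma)\le\epsilon,\qquad N_m^\mu(\Sigma)\le\epsilon\mu^{m-n-3}. \tag{6.1}$$
*Then there is a control $(b,f)$, supported in $(-T,-T/2)\times\overline B_{R'+2/\mu}$, such that $\Sigma'=(b,f)\cdot\Sigma$ has radius $R'+3/\mu$ and*
$$\|b\|_{C^i}+\|f\|_{C^i}\le C_i\epsilon^{1/2}\rho^{3i+7}\qquad(i\ge0), \tag{6.2}$$
$$N_i^\mu(\Sigma')\le C_i\big(N_i^\mu(\Sigma)+\mu^{i-1}\big)\qquad(i\ge1), \tag{6.3}$$
$$N_0^\mu(\Sigma')\le\epsilon\mu^{-1/2}. \tag{6.4}$$

*Proof.* **The control.** By (3.1), $N_1^\mu(\Sigma)\le C\epsilon\mu$, so Lemma 3.1 applies to $E$. Apply Lemma 4.2 to $-\mathcal A(E)$, with $2$ in place of $q$, and to $-\rho^{-6}u$. By (6.1) we obtain
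$$-\mathcal A(E)=H_0\Big(v_0+\sum r_jv_jK_2(s_j)\Big)+O(\epsilon\mu^{-3}), \tag{6.5}$$
$$-\rho^{-6}u=H_0^{q-1}\Big(\tilde v_0+\sum r_j\tilde v_jK_q(s_j)\Big)+O(\epsilon\mu^{-3}), \tag{6.6}$$
with $\|v_j\|_i+\|\tilde v_j\|_i\le C_i\Lambda\mu^{i-2}$. In particular $|v_j|\le\Lambda/2$ for large $\mu$.

Choose $\chi(x)$ equal to $1$ on $B_{R'+1/\mu}$ and supported in $\overline B_{R'+2/\mu}$, with $\|\chi\|_i\le C_i\mu^i$. For $j\ge1$ set
$$a_j=2\chi\sqrt{r_j(\Lambda+v_j)},\qquad\tilde a_j=\tilde v_j\sqrt{\frac{r_j}{\Lambda+v_j}},$$
and set
$$a_0=v_0-\chi^2\Lambda\overline K_2,\qquad\tilde a_0=\tilde v_0 .$$
These functions are smooth and satisfy (5.7). Moreover, for $j\ge1$,
$$\tfrac14a_j^2=r_j(\chi^2\Lambda+v_j),\qquad\tfrac12a_j\tilde a_j=r_j\tilde v_j . \tag{6.7}$$

Define $b,\tilde f$ by (5.6), and put $f=\rho^6\tilde f$. Both $b$ and $\tilde f$ have $C^i$ norm at most $C_i\epsilon^{1/2}\rho\lambda^i$, which gives (6.2). Rays move by at most $CT<1/\mu$ during $[-T,0]$, which gives the claim about the radius. Write $\Sigma'=(E',u')$.

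**High derivatives.** For $0\le\tau\le1$, apply Lemma 5.2 to the pair $(\tau b,b)$ with $q=2$. It shows that $G_\tau=I_{\tau b}(bH)$ satisfies $\|G_\tau\|_i\le C_i\epsilon\rho^2\mu^{i-2}$. Lemma 3.2 and (3.3) give
$$\|S_{\tau b}^{\pm1}-\mathrm{Id}\|_i\le C_i\epsilon\rho^2\mu^{i-1}\qquad(i\ge1). \tag{6.8}$$
By (3.2), the maps $E_\tau=S_{\tau b}\circ E$ satisfy
$$\|E_\tau-\mathrm{Id}\|_i\le C_i\big(\|E-\mathrm{Id}\|_i+\epsilon\rho^2\mu^{i-1}\big)\qquad(i\ge1). \tag{6.9}$$
Also
$$\rho^{-6}u'=\rho^{-6}u\circ S_b^{-1}+I_b(\tilde fH^{q-1})+\rho^{-6}I_b(\mathsf X_{bH}\sigma). \tag{6.10}$$
Estimate the first term by (3.2) and (6.8), and the other two by (5.9). Together with (6.9), this proves (6.3).

**The size of $u'$.** The first term of (6.10) is $\rho^{-6}u+O(\epsilon^2\mu\rho^2)$. By (5.8), (6.6) and (6.7), the second is $-\rho^{-6}u+O(\epsilon\mu^{-3})$. The third is $O(\epsilon/\rho)$. Hence
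$$\rho^{-6}\|u'\|_0\le C\epsilon\mu^{-3}. \tag{6.11}$$

**The size of $E'$.** By (5.8) and (6.7),
$$\int_0^1G_\tau\,d\tau=H_0\Big(v_0+\sum r_jv_jK_2(s_j)\Big)+H_0\chi^2\Lambda\Big(\sum r_jK_2(s_j)-\overline K_2\Big)+O(\epsilon\mu^{-3}).$$
The second term is $O(\Lambda T\mu^4)$, by (4.2) with $v=1$. So (6.5) gives
$$\int_0^1G_\tau\,d\tau=-\mathcal A(E)+O(\epsilon\mu^{-3}).$$

Write $E_\tau=(X_\tau,\Xi_\tau)$. Lemma 3.2 and Euler's identity give
$$\partial_\tau\mathcal A(E_\tau)=G_\tau\circ E_\tau-\big((\partial_xG_\tau)\circ E_\tau\big)\cdot(X_\tau-x)=G_\tau+O(\epsilon^2\rho^4).$$
Integrating in $\tau$, we obtain $\|\mathcal A(E')\|_0\le C\epsilon\mu^{-3}$.

By (6.9), $\|E'-\mathrm{Id}\|_1\le c_0$. Lemma 3.1, (6.9) and (6.1) give $\|\mathcal A(E')\|_m\le C\epsilon\rho^2\mu^{m-1}$. Interpolation and Lemma 3.1 now yield
$$\|E'-\mathrm{Id}\|_0\le C\|\mathcal A(E')\|_1\le C\epsilon\mu^{-2}(\mu\rho)^{2/m}\le C\epsilon\mu^{-1},$$
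because $m\ge2A+2$. With (6.11), this proves (6.4) for large $\mu$. ∎

## 7. Proof of Theorem 2.1

By (6.2), a fixed $D$ gives convergence of only finitely many derivatives. We therefore let $D$ increase, but only when the current state allows it.

For $D\ge14A$ put
$$m(D)=\lceil(4D+2)(D+n+3)\rceil,\qquad\mu^+=\mu^{(4D+2)/(4D+1)} .$$
For $D'\in\{D,D+\frac14\}$, comparing exponents gives
$$\mu^{-D-1/2}\le(\mu^+)^{-D'},\qquad\mu^{m(D')}\le(\mu^+)^{m(D')-D'-n-3}. \tag{7.1}$$

Choose $\mu_*(D)$ so large that the following hold for $\mu\ge\mu_*(D)$ and $m=m(D)$.

1. Proposition 6.1 applies, and $\mu^+\ge2\mu$.
2. Its output satisfies $N_m^\mu(\Sigma')\le\mu^m$. This is possible by (6.1) and (6.3).
3. Its control satisfies $\|b\|_{C^i}+\|f\|_{C^i}\le1/\mu$ for all $i$ with $2A(3i+7)+4\le D$. This is possible by (6.2).

Call a state *$(D,\mu)$-small* if $\mu\ge\mu_*(D)$ and (6.1) holds with $m=m(D)$. By (6.4) and (7.1), the output $\Sigma'$ of a $(D,\mu)$-small state is $(D',\mu^+)$-small provided that
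$$\mu^+\ge\mu_*(D')\quad\text{and}\quad N^\mu_{m(D')}(\Sigma')\le\mu^{m(D')}. \tag{7.2}$$
Condition (7.2) always holds for $D'=D$.

Set
$$D_0=2A(3k+7)+4,\qquad\mu_0=\max\{\mu_*(D_0),6/\delta\}.$$
In the theorem take $m=m(D_0)$ and $\epsilon_0=\mu_0^{-D_0}$. The given state $\Sigma_0$ is then $(D_0,\mu_0)$-small.

Given a $(D_j,\mu_j)$-small state $\Sigma_j$, Proposition 6.1 produces a control $(b_j,f_j)$ and a state $\Sigma_{j+1}$. Put $\mu_{j+1}=\mu_j^+$, computed with $D=D_j$. Put $D_{j+1}=D_j+\frac14$ if (7.2) holds for this value, and $D_{j+1}=D_j$ otherwise. Since $\sum3/\mu_j\le6/\mu_0\le\delta$, all radii are at most $R+\delta$. So the construction continues indefinitely.

*We claim that $D_j\to\infty$.* Otherwise $D_j=D$ for all large $j$, and then $\mu_j/\mu_{j-1}\to\infty$. Put $m'=m(D+\frac14)$ and
$$y_j=\mu_j^{-m'}N^{\mu_j}_{m'}(\Sigma_{j+1}).$$
These numbers are finite, since the states are smooth and trivial for large $|x|$. By (6.3), for large $j$,
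$$y_j\le C\Big((\mu_{j-1}/\mu_j)^{m'}y_{j-1}+\mu_j^{-1}\Big),$$
with $C$ independent of $j$. Thus $y_j\to0$. Hence (7.2) eventually holds with $D'=D+\frac14$, a contradiction.

By the claim and property 3, the series $b=\sum b_j$ and $f=\sum f_j$ converge in $C^i(\mathbb R^{1+n})$ for every $i$. Their sums have the required supports, and $\|b\|_{C^k}+\|f\|_{C^k}\le2/\mu_0\le\delta$.

The intervals $(-T_j,-T_j/2)$, where $T_j=\mu_j^{-2n-9}$, are disjoint and ordered in time. By (2.2),
$$\Big(\sum_{l<j}b_l,\ \sum_{l<j}f_l\Big)\cdot\Sigma_0=\Sigma_j=(E_j,u_j).$$
The left side converges pointwise to $(b,f)\cdot\Sigma_0$, by continuous dependence for ordinary differential equations. On the right,
$$\|E_j-\mathrm{Id}\|_0+\|u_j\|_0\le\mu_j^{6A-D_j}\to0.$$
Therefore $(b,f)\cdot\Sigma_0=(\mathrm{Id},0)$. ∎

## 8. Proofs of the main theorems

### 8.1. Localization

Choose Gaussian coordinates for a spacelike hypersurface through a point of $U$. In them $g=-dt^2+h(t,x)$, and we may assume that $h(0,0)$ is Euclidean. Take $0<r<1$ so small that $\mathcal B=(-r,r)\times B_{6r}$ is relatively compact in the chart and in $U$, and that null curves satisfy $|dx/dt|<2$ on $\overline{\mathcal B}$. Extend $h$ as in §2, keeping this bound. For all sufficiently close metrics, $dt$ is timelike and the same bound holds. Put
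$$\mathcal C_0=[-\tfrac r4,-\tfrac r8]\times\overline B_{r/4},\qquad\mathcal C=[-\tfrac r2,0]\times\overline B_r .$$

All our perturbations are supported in $\mathcal C$. No null geodesic is trapped in $\mathcal B$, and one that meets $\mathcal C$ crosses $\mathcal B$ from $t=-r$ to $t=r$. It therefore suffices to compare future null geodesics in the extended model between $t=-r$ and $t=0$. Past-directed geodesics are obtained by reversing the parameter.

Rays that meet $\mathcal C_0$ have $|x|<3r/4$ at $t=0$. We apply Theorem 2.1 with $R=3r/4$, with $k$ as large as we wish, and with $\delta\le r/16$ as small as we wish. Fix a coordinate ball $W\Subset\operatorname{int}\mathcal C_0$ and a point $o\in W$.

### 8.2. Proof of Theorem A

Let $g'$ be close to $g$. Cutting off $g'-g$ without changing it on $W$, we may assume that it is supported in $\operatorname{int}\mathcal C_0$. Solve the null condition for $g'$ as $\xi_0=-H'(t,x,\xi)$. The future null geodesics of $g'$ are then the trajectories of $H'$, which has degree one.

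Given $z\in Z$, follow the null $g$-geodesic with data $z$ at $t=0$ back to $t=-r$. From there, follow the $g'$-geodesic with the same position and velocity forward to $t=0$. Let $E(z)$ be its final data. Let $u(E(z))$ be the affine length of the second segment minus that of the first. Then $(E,u)$ is a state of radius $R$ for $q=0$. It tends to $(\mathrm{Id},0)$ in $C^\infty$ as $g'\to g$.

Apply Theorem 2.1 with
$$\sigma(t,z)=\int_t^0H^{-1}(t',\Phi_{t',t}z)\,dt' ,$$
which satisfies $P_0\sigma=-H^{-1}$. Put $t_1=-r/8$ and define
$$\tilde g=g'\quad\text{for }t\le t_1,\qquad\tilde g=\frac{1+f}{1+b}\,g_b\quad\text{for }t\ge t_1 .$$
Both formulas equal $g$ near $t=t_1$. Thus $\tilde g$ is smooth, equals $g'$ on $W$, and equals $g$ outside $\mathcal C$. It lies in $\mathcal N$ if we first choose $k,\delta$ suitably and then take $g'$ close enough to $g$.

Consider the null $\tilde g$-geodesic that starts at $t=-r$ like the $g$-geodesic with data $z$. It arrives at $t=0$ with data $S_bE(z)=z$. Hence $\tilde g$ is invisible.

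Let $z(t)$ be its trajectory. For $t\ge t_1$ we have $\frac d{dt}\sigma(t,z(t))=-H^{-1}+\mathsf X_{bH}\sigma$. By (2.1), its affine length over $[t_1,0]$ is
$$\int_{t_1}^0(1+f)H^{-1}\,dt=\sigma(t_1,z(t_1))+I_b\big(fH^{-1}+\mathsf X_{bH}\sigma\big)(z).$$
The first term is the length of the $g'$-geodesic over the same interval. The second is $-u(S_b^{-1}z)=-u(E(z))$. So the total length equals that of the $g$-geodesic, and $\tilde g$ is strongly invisible. This proves the second assertion of the theorem.

For the first assertion put $d=n+1$, and fix any metric $g_*$ on $M$. Let $\Psi$ be a local diffeomorphism and $\Omega$ a positive function. The $l$-jet at $o$ of $\Omega\Psi^*g_*$ is a smooth function of the $(l+1)$-jet of $\Psi$ and the $l$-jet of $\Omega$. These parameters form a manifold of dimension
$$d\binom{d+l+1}d+\binom{d+l}d .$$
The $l$-jets of metrics have dimension $\frac{d(d+1)}2\binom{d+l}d$. Since $d\ge3$, this is larger for large $l$. Fix such an $l$. The jets at $o$ of metrics conformally diffeomorphic to $g_*$ then form a set of measure zero.

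By the second assertion, the $l$-jets of strongly invisible perturbations in $\mathcal N$ fill a neighbourhood of the jet of $g$. Countably many null sets cannot cover this neighbourhood. ∎

### 8.3. Proof of Theorem B

First fix $q$. There is a smooth $q$-tensor $F^0$, supported in $W$, which is not a gauge field for $g$ on any neighbourhood of $o$. For $q=0$ this is clear.

For $q\ge1$, symmetric $q$-tensors modulo multiples of $g$ form a bundle of rank
$$\binom{n+q}n-\binom{n+q-2}n.$$
This rank is strictly increasing in $q$ because $n\ge2$. The operator $d^s$ descends to these quotient bundles. By counting dimensions, its induced linear map from $(l+1)$-jets to $l$-jets at $o$ is not onto for large $l$. Choose $F^0$ with a jet outside the image.

Let $u(z)$ be the integral of $F^0$ along the null $g$-geodesic of the model with data $z$ at $t=0$. It has degree $q-1$. After multiplying $F^0$ by a small nonzero constant, we may apply Theorem 2.1 to $(\mathrm{Id},u)$ with $\sigma=0$. We obtain $S_b=\mathrm{Id}$ and $u+I_b(fH^{q-1})=0$. Put
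$$F=F^0+f\,(1+b)^{q-1}\,dt^{\otimes q}.$$
By (2.1), the integral of $F$ along the null $g_b$-geodesic with data $z$ at $t=0$ is
$$u(S_b^{-1}z)+I_b(fH^{q-1})(z)=0 .$$
Thus $F$ integrates to zero over each passage of a light ray through $\mathcal B$. Near $o$ we have $g_b=g$ and $F=F^0$, so $F$ is not a gauge field for $g_b$.

Now choose countably many disjoint open sets in a fixed relatively compact coordinate ball in $U$. Carry out this construction in each of them, using every $q$ infinitely often. Given $k$ and $\delta$, make the $i$th metric perturbation smaller than $2^{-i}\delta$ in $C^{k+i}$. The sum is smooth and small in $C^k$, and it defines $\tilde g$.

Each of the tensors still integrates to zero over every passage through its own cylinder. Their supports lie in disjoint cylinders, so no nontrivial finite combination of those of order $q$ is a gauge field. ∎

### 8.4. Proof of Theorem C

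Here $h=dx^2$, so every $g_b$ has the required form. Part (b) follows from §8.3. For part (c), we may assume $\delta<1$ and apply Theorem 2.1 to the state $(S^{-1},0)$.

For (a), take $g'=-c_1^2dt^2+dx^2$, where $c_1-1$ is small and supported in $\operatorname{int}\mathcal C_0$, and $c_1=e^{\varepsilon x_1^2}$ on $W$ with $\varepsilon\ne0$. Follow §8.2, but omit the factor $(1+f)/(1+b)$, which affects only affine parameters. The result is the invisible metric $-(c_1+b)^2dt^2+dx^2$.

On $W$ this metric is conformal to the product $-dt^2+e^{-2\varepsilon x_1^2}dx^2$. The scalar curvature of the product is
$$\mathrm{Scal}=4(n-1)\,\varepsilon\,e^{2\varepsilon x_1^2}\big(1-(n-2)\varepsilon x_1^2\big),$$
which is not constant on any open set. Its Schouten tensor $\mathsf P$ satisfies
$$\nabla_1\mathsf P_{tt}-\nabla_t\mathsf P_{1t}=\frac{\partial_1\mathrm{Scal}}{2n(n-1)}\not\equiv0 .$$
So the Cotton tensor does not vanish, and the metric is not conformally flat. ∎
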